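\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\bt}{\bar\theta}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Heisenberg models on trees and lattices]
{Critical temperature of Heisenberg models on regular trees and on
high-dimensional lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum spin systems of large coordination number through their
random-loop representation. On regular trees of large degree we prove, for
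every loop weight, that there is a single critical inverse temperature and
that it is a convergent series in the inverse degree. Bj\"ornberg and Ueltschi
found the first two terms and conjectured that they also hold on
high-dimensional cubic lattices. We prove this conjecture for the
spin-$\frac12$ XY model, the Heisenberg antiferromagnet, and the XXZ models
between them. For the remaining XXZ models, including the ferromagnet, we
prove the conjectured lower bound. For the spin-1 nematic model the conjecture
is false.
\end{abstract}

\maketitle

\section{Introduction and main results}

Our aim is to locate the phase transition in a family of quantum spin systems
when the coordination number is large. Bj\"ornberg and Ueltschi \cite{BU}
computed two terms of the critical inverse temperature on the tree with $d$
offspring per vertex. They conjectured that the same terms, with $d=2\nu-1$,
are correct on $\ZZ^\nu$. We first strengthen their theorem to a sharp
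transition that covers all temperatures. We then turn to the lattice, where
the conjecture turns out to be true for the spin-$\frac12$ XXZ model with
anisotropy $\Delta\in[-1,0]$, and false for spin 1. For $\Delta\in(0,1]$ we
obtain only one of the two conjectured inequalities.

\subsection{Random-loop model}

Take a finite graph and attach a circle $[0,1]$, with endpoints identified, to
each vertex and each edge. The edges carry independent Poisson processes of
rate $\beta$, whose points are called \emph{links}. Each link is independently
a \emph{cross} with probability $u$ and a \emph{double-bar} otherwise. A
\emph{loop} moves along the circle of a vertex until it meets a link, and then
jumps to the other end of that link. It keeps its direction at a cross and
reverses it at a double-bar. Let $\ell(\om)$ be the number of loops of the
configuration $\om$. Adding a link changes $\ell$ by at most one, and lowers
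it by one if the ends of the link lie on different loops.

Given $\theta>0$, we write $\PP$ and $\EE$ for the probability measure with
density proportional to $\theta^{\ell(\om)}$, and for its expectation. We put
$\bt=\max(\theta,1/\theta)$ and $b=\beta/\theta$. An edge is \emph{occupied}
if it carries a link, and \emph{multiple} if it carries at least two.

Let $T_m$ consist of generations $0,\dots,m$ of the tree with root $\rho$ and
$d$ offspring per vertex. Let $\sigma_m$ be the probability, in the model on
$T_m$, that the loop through $(\rho,0)$ visits generation $m$. Define
\begin{equation}\label{formula}
\beta_*(d)=\theta\Bigl(\frac1d+\frac{\alpha_*}{d^2}\Bigr),\qquad
\alpha_*=1-\theta u(1-u)-\tfrac16\theta^2(1-u)^2 .
\end{equation}
The theorem of \cite{BU} concerns $b=d^{-1}+\alpha d^{-2}$ with $\alpha$
bounded. For fixed $\delta>0$ and large $d$, it says that $\sigma_m\to0$ if
$\alpha\le\alpha_*-\delta$, and that $\liminf\sigma_m>0$ if
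$\alpha\ge\alpha_*+\delta$. Betz, Ehlert and Lees \cite{BEL} obtained the
first order for $\theta\geq1$, with $d\beta$ bounded, and also treated
Galton--Watson trees. For $\theta\neq1$ these results leave open whether a
critical point exists, and what happens when $\beta\gg1/d$.

More is known for $\theta=1$, where the links are independent. Infinite loops
were found by Angel \cite{Ang}, and \eqref{formula} was obtained in
\cite{BU1}. Sharpness for large $d$ is due to Hammond \cite{Ham1,Ham2} and to
Hammond and Hegde \cite{HH}. Betz, Ehlert, Lees and Roth \cite{BELR} proved
local sharpness for $d\ge3$, global sharpness for $d\ge16$, and an asymptotic
expansion to all orders. They point out that their techniques do not directly
apply when $\theta\ne1$.

\subsection{Quantum spin systems}

Let $\Lambda=(\ZZ/L\ZZ)^\nu$, where $L$ is always even. Write
$\leftrightarrow$ for membership of the same loop, and set
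\begin{gather*}
\kappa(x)=\PP\bigl((0,0)\leftrightarrow(x,0)\bigr),\qquad
G(x)=\int_0^1\PP\bigl((0,0)\leftrightarrow(x,t)\bigr)\dd t,\\
m_L=\frac1{|\Lambda|}\sum_x\kappa(x),\qquad \chi_L=\sum_xG(x).
\end{gather*}
There is \emph{long-range order} if $\liminf_Lm_L>0$. Let $\bc^{(\nu)}$ be the
infimum of the values of $\beta$ at which this occurs.

For integer $\theta\ge2$, the loops represent the hamiltonian
\begin{equation}\label{ham}
H=-\sum_eA_e,\qquad A_e=u\mathsf T_e+(1-u)\mathsf Q_e,
\end{equation}
on $\bigotimes_{x\in\Lambda}\CC^\theta$. The sum runs over edges,
$\mathsf T|i,j\rangle=|j,i\rangle$, and
$\mathsf Q|i,j\rangle=\delta_{ij}\sum_k|k,k\rangle$; see \cite{Toth,AN,Uel}.
For $\theta=2$ and $u=\frac12(1+\Delta)$ this is, up to a constant and a
change of basis, the XXZ hamiltonian
\[
-2\sum_{\{x,y\}}\bigl(S_x^{(1)}S_y^{(1)}+S_x^{(2)}S_y^{(2)}
+\Delta S_x^{(3)}S_y^{(3)}\bigr),
\]
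and $\langle S^{(1)}_0S^{(1)}_x\rangle=\frac14\kappa(x)$. The values
$\Delta=1,0,-1$ give the ferromagnet, the XY model and the antiferromagnet.
For $\theta=3$ it is the spin-1 hamiltonian
$-\sum(u\,\vec S_x\cdot\vec S_y+(\vec S_x\cdot\vec S_y)^2)$, and $\kappa$ is
proportional to the nematic correlation function.

For $u\le\frac12$, long-range order at low temperature in high dimension
follows from reflection positivity \cite{DLS,Uel,BKN}. For the ferromagnet,
spontaneous magnetization at low temperature is proved in the recent preprint
\cite{OAI}. We know of no earlier rigorous determination of the second-order
term of $\bc^{(\nu)}$ for any of these quantum models.

\subsection{Main results}

We begin with trees.

\begin{theorem}\label{thm-tree}
For each $\theta>0$ there is $d_0$ such that, for $d\ge d_0$ and $u\in[0,1]$,
there is a number $\bc$ with the following properties.
\begin{itemize}
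\item If $\beta\le\bc$ then $\sigma_m\to0$, exponentially fast if $\beta<\bc$.
\item For every $\beta>\bc$ we have $\liminf_m\sigma_m>0$.
\item For $\beta\le33\bt/d$ the limit of $\sigma_m$ exists. As
$\beta\downarrow\bc$ it is asymptotic to a positive multiple of $\beta-\bc$.
\end{itemize}
Moreover $\bc=\theta\sum_{j\ge0}\alpha_jd^{-j-1}$, where the series converges,
the $\alpha_j$ are polynomials in $\theta$ and $u$, $\alpha_0=1$ and
$\alpha_1=\alpha_*$.
\end{theorem}

The convergence of the series appears to be new even for $\theta=1$. The next
result concerns spin $\frac12$ on the lattice.

\begin{theorem}\label{thm-half}
Let $\theta=2$ and $\beta_*=\beta_*(2\nu-1)$. For each $A>0$ there are $C$ and
$\nu_0$ such that the following hold for $u\in[0,1]$, $\nu\ge\nu_0$ and
$L\ge L_0(\nu,A)$.
\begin{itemize}
\item[(a)] If $\beta\le\beta_*-C\nu^{-3}$, then $\chi_L\le C\nu^2$ and
$\kappa$ decays exponentially, uniformly in $L$.
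\item[(b)] If $\beta\ge\beta_*+C\nu^{-3}$ and $u\le\frac12$, then
$m_L\ge\nu^{-9}$.
\item[(c)] If $\beta_*+C\nu^{-3}\le\beta\le\frac3{2\nu}$, then
$\chi_L\ge\nu^A$.
\end{itemize}
\end{theorem}

In particular, for $-1\le\Delta\le0$,
\begin{equation}\label{xxz}
\bc^{(\nu)}=\frac1\nu+\frac1{\nu^2}\Bigl[1-\tfrac16(1-\Delta)(2+\Delta)\Bigr]
+O(\nu^{-3}).
\end{equation}
This is the formula conjectured in \cite{BU}, with a better error term. For
$0<\Delta\le1$ we prove ``$\ge$'' in \eqref{xxz}. Part (c) shows that the
susceptibility then exceeds any fixed power of $\nu$ just above the predicted
point, but we do not prove long-range order there. The only missing ingredient
is the infrared bound \eqref{irb} below.

For larger spin the conjecture fails at leading order. Put $t_2=2$ and
\[
t_\theta=2\,\frac{\theta-1}{\theta-2}\log(\theta-1)\qquad(\theta\ge3).
\]
For $\theta\geq3$ we have $t_\theta<\theta$, because $2y\log y<y^2-1$ when
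$y>1$.

\begin{theorem}\label{thm-one}
Let $\theta\ge2$ be an integer and $t>t_\theta$. There are $c>0$ and $\nu_0$
such that $m_L\ge c$ whenever $u\le\frac12$, $\nu\ge\nu_0$,
$\beta\ge t/(2\nu)$ and $L\geq L_0(\nu)$.
\end{theorem}

Thus the spin-1 model with $u\le\frac12$ has
$\limsup_\nu\nu\bc^{(\nu)}\le2\log2$, while \eqref{formula} predicts the limit
$\frac32$. The number $t_\theta$ is the mean-field transition point, found for
$u=1$ on the complete graph in \cite{Bj}. That transition is of first order
when $\theta\ge3$, and the tree with free boundary does not detect it.
Transferring such transitions to high dimension by infrared bounds is an idea
of Biskup and Chayes \cite{BC}, who treated classical spins.

\section{Proof of the result for trees}

Write $\eps=1/d$, $s=db$ and $K=33\bt/\theta$. Constants in this section
depend only on $\theta$. We treat bounded and large values of $s$ separately.

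\begin{proposition}\label{prop-small}
There is a function $M(s,\eps)$, analytic for $|s|<2K$ and small $|\eps|$,
whose Taylor coefficients in $\eps$ are polynomials in $s,\theta,u$, with
\begin{equation}\label{Mexp}
M(s,\eps)=s-\eps s^2+\eps s^3(1-\alpha_*)+O(\eps^2),
\end{equation}
such that $\sigma_m$ converges when $d$ is large and $0<s\le K$. The limit is
positive if and only if $M>1$, and is asymptotic to a positive multiple of
$M-1$ as $M\downarrow1$. If $M<1$ the convergence is exponentially fast.
\end{proposition}

\begin{proposition}\label{prop-large}
If $d\ge192\bt^2$ and $\beta>32\bt/d$, then $\sigma_m\ge\frac12$ for all $m$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-tree}]
Cauchy's estimates give $\partial_sM=1+O(\eps)$ on $[0,K]$. By Rouch\'e's
theorem, the equation $M=1$ has a unique solution $s_{\rm c}(\eps)$, analytic
in a disc around $\eps=0$ which does not depend on $u$. Solving order by order
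gives polynomial coefficients, and $s_{\rm c}=1+\alpha_*\eps+O(\eps^2)$. Take
$\bc=\theta s_{\rm c}(1/d)/d$. The two propositions together cover all
$\beta>0$.
\end{proof}

For Proposition \ref{prop-small} we cut the tree at edges with a single link,
as in \cite{Ang,BU,BELR}. The new point is that the weight $\theta^\ell$
enters only through one sequence $r_m$, which converges very fast.
Proposition \ref{prop-large} extends results of \cite{Ham1,HH}. As in those
papers we follow the loop as a walk, but we use only bounds on its jump rates,
and not independence.

\subsection{Preliminary calculations}\label{sec-prelim}

We first recall from \cite{BU} the effect of two links at uniform times on an
isolated edge. Links of different types give one loop, and links of the same
type give two. In the second case, fix a point on one of the circles. Its loop
covers an arc of that circle, of mean length $\frac23$. On the other circle it
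covers the complementary arc if the links are crosses, and the same arc if
they are double-bars.

Let $\mathrm d\om$ be the measure under which an edge carries $j$ links with
mass $1/j!$, with uniform times and independent types. Let
$Z_m=\int\theta^{\ell(\om)}\beta^{|\om|}\dd\om$ on $T_m$, where $|\om|$ is the
number of links. The \emph{cluster} is the component $C$ of $\rho$ in the
graph of multiple edges, together with the links $\om_C$ on its edges. For
$v\in C$, let $|v|$ be its generation and $c_v$ its number of children in $C$.
Let $a_v$ be the length at $v$ of the loop of $\om_C$ through $(\rho,0)$.

A single link on an edge of a tree always merges two loops. So an edge that
leaves $C$ at $v$ contributes, together with the subtree below it, the factor
$(1+b)Z_{m-|v|-1}$. In particular, for $m\geq1$,
\[
r_m:=\PP(C=\{\rho\})=\theta\bigl((1+b)Z_{m-1}\bigr)^d/Z_m .
\]
Put $r_0=1$, and $r_m=0$ for $m<0$. Using this identity at each vertex of $C$,
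we find that the law of the cluster in $T_m$ is
\begin{equation}\label{law}
\prod_{v\in C}r_{m-|v|}\dd W,\qquad
\mathrm dW=\theta^{\ell(\om_C)-|C|}(1+b)^{1-|C|}\beta^{|\om_C|}\dd\om_C .
\end{equation}
Here $|C|$ is the number of vertices. The measure $W$ lives on all finite
clusters of the infinite tree and does not depend on $m$.

Group the clusters with $k$ edges by their shape as ordered rooted trees.
There are at most $4^k$ shapes, and the number of copies of a shape is
\[
\prod_v\binom d{c_v}=\eps^{-k}\prod_v\frac1{c_v!}\prod_{0\le i<c_v}(1-i\eps).
\]
For complex $|\eps|\le1$ the product over $v$ on the right has modulus at most
one. Also $|\om_C|\ge2k$ and $1\le\ell(\om_C)\le|\om_C|-k+1$, so that
$\theta^{\ell(\om_C)-|C|}\le\bt^{|\om_C|}$. Since $\beta=\theta s\eps$, the
clusters with $k$ edges have total absolute weight at most $(c|\eps|)^k$. This
holds for complex $|s|\le2K$ and small complex $\eps$.

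It follows that $\int r^{|C|}\dd W=r+O(\eps)$ is analytic in $(s,\eps,r)$ for
$|r|<2$. Hence the equation $\int r^{|C|}\dd W=1$ has a unique root
$r=r(s,\eps)$ in this disc, and the root is analytic. With $p=b/(1+b)$ define
\begin{equation}\label{Mdef}
M=\int\sum_{v\in C}a_v\,(d-c_v)p\;r^{|C|}\dd W,\qquad\text{where }
(d-c_v)p=\frac{(1-c_v\eps)s}{1+s\eps}.
\end{equation}
This is analytic too. Each order in $\eps$ involves finitely many shapes and
numbers of links, and only nonnegative powers of $\theta$. So the coefficients
are polynomials.

To first order only $C=\{\rho\}$ and a single edge with two links contribute.
With
\begin{align*}
q&=\theta u(1-u)+\tfrac12\theta^2\bigl(u^2+(1-u)^2\bigr),\\
q'&=2\theta u(1-u)+\tfrac12\theta^2\bigl(u^2+\tfrac43(1-u)^2\bigr),
\end{align*}
we get $r=1-\eps s^2q+O(\eps^2)$ and
$M=r(s-\eps s^2)+\eps s^3q'+O(\eps^2)$. As $q'-q=1-\alpha_*$, this is
\eqref{Mexp}.

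\subsection{Proof of Proposition \ref{prop-small}}

Now $\eps=1/d$ and $0<s\le K$, so $r\in(0,1]$. Let
$w_j=\int\#\{v\in C:|v|=j\}\dd W$. For large $d$ we have $w_0\le2$ and
$\sum_{j\ge1}4^jw_j\le1$. Since \eqref{law} has mass one,
\[
\frac1{r_m}=\int\prod_{v\in C\setminus\{\rho\}}r_{m-|v|}\dd W\quad(m\ge0),
\qquad \frac1r=\int r^{|C|-1}\dd W .
\]
Hence $|r_m-r|\le\sum_{j\ge1}w_j|r_{m-j}-r|$. The bound $|r_m-r|\le4^{-m}$ is
trivial for $m\le0$, and follows for all $m$ by induction. Thus \eqref{law} is
within $O(4^{-m})$ of $r^{|C|}\dd W$ in total variation. The cluster reaches
generation $m$ with probability at most $w_m\le4^{-m}$.

Given the cluster, the edges leaving it independently carry one link with
probability $p$, at a uniform time. The subtrees below them carry independent
copies of the model. The loop of $(\rho,0)$ is its loop in $\om_C$, merged
with the loops attached to it by these single links. Setting $\sigma_j=1$ for
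$j\le0$, we obtain
\begin{equation}\label{rec}
\begin{gathered}
\sigma_m=\Phi(\sigma_{m-1},\sigma_{m-2},\dots)+O(4^{-m}),\\
\Phi(x_1,x_2,\dots)=1-\int\prod_{v\in C}(1-pa_vx_{|v|+1})^{d-c_v}\,r^{|C|}\dd W .
\end{gathered}
\end{equation}
The function $\Phi$ is increasing, and continuous under pointwise convergence.
The numbers $\phi_j=\partial_j\Phi(0)$ decay exponentially and sum to $M$. The
function $\phi(x)=\Phi(x,x,\dots)$ is strictly concave on $[0,1]$, with
$\phi(0)=0$ and $\phi'(0)=M$. So its largest fixed point $\sigma$ is positive
exactly when $M>1$. Its first three derivatives are bounded and continuous in
$\beta$, so $\sigma\sim2(M-1)/|\phi''(0)|$ as $M\downarrow1$.

By \eqref{rec}, $\limsup\sigma_m\le\phi(\limsup\sigma_m)$ and
$\liminf\sigma_m\ge\phi(\liminf\sigma_m)$. Thus $\limsup\sigma_m\le\sigma$,
and $\liminf\sigma_m$ is either $0$ or $\sigma$. If $M<1$, exponential decay
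follows by induction from
$\sigma_m\le\sum_j\phi_j\sigma_{m-j}+O(4^{-m})$.

It remains to show that $\liminf\sigma_m>0$ when $M>1$. For large $d$ we then
have $dp\ge0.7$ and $r_m\ge\frac23$. The event $C=\{\rho\}$ and concavity give
\[
\sigma_m\ge r_m\bigl(1-(1-p)^d\bigr)\sigma_{m-1}\ge\tfrac13\sigma_{m-1},
\]
so $\sigma_m\ge3^{-m}$. Choose $J$ and $M'$ with
$1<M'<\phi_1+\dots+\phi_J$. There is $x_0>0$ such that
$\Phi(x,\dots,x,0,0,\dots)\ge M'x$ for $x\le x_0$, where $x$ appears $J$
times. Let $y_m=\min(x_0,\sigma_{m-1},\dots,\sigma_{m-J})$, so that
$y_m\ge\min(x_0,3^{-m})$. For large $m$, \eqref{rec} gives
$\sigma_m\ge M'y_m-O(4^{-m})\ge y_m$. Hence $y_m$ is eventually nondecreasing.
\qed

\subsection{Proof of Proposition \ref{prop-large}}

Follow the loop of $(\rho,0)$ at unit speed, revealing the links incident to
each point as it is visited. We call this the \emph{walk}. Its history depends
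only on the links in the revealed region. Given the history up to a stopping
time, the links elsewhere therefore form a Poisson process weighted by
$\theta^\ell$. Adding a link multiplies this weight by a factor in
$[1/\bt,\bt]$. Consequently, on each unrevealed edge at its current position,
the walk finds links at a conditional rate in $[\beta/\bt,\beta\bt]$. Also, an
unrevealed set of length $w$ contains a link with conditional probability at
most $\beta\bt w$.

We prove the following claim by induction from the leaves. \emph{Given the
history up to its first arrival at a vertex $y$, with probability at least
$\frac12$ the walk reaches generation $m$ before it returns to the parent of
$y$.} For $y=\rho$, returning to the parent means closing the loop. The claim
is trivial in generation $m$.

Suppose the claim holds for the children of $y$. By symmetry, assume that the
walk arrives at $(y,t)$ and moves upwards. At this moment the subtree of $y$
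is unrevealed, and the entry link is the only known link to the parent. Stop
the walk when it reaches generation $m$ or returns to the parent. Let $N$ be
the number of children of $y$ that it enters. By induction
$\PP(N>k)\le2^{-k}$, so $\EE N\le2$.

Let $\tau$ be the time spent at $y$ while fewer than $d/2$ children have been
entered. During this time new children are entered at rate at least
$d\beta/(2\bt)$. Hence $\EE\tau\le4\bt/(d\beta)$. Put $w=32\bt/(d\beta)<1$,
and let $U$ be the arc $(t-w,t)$. Consider the following events.
\begin{enumerate}
\item $N\ge d/2$. This has probability at most $4/d$.
\item A new link to the parent is found during the time $\tau$. This has
probability at most $\beta\bt\,\EE\tau\le4\bt^2/d$.
\item $\tau\ge w$. This has probability at most $\frac18$.
\item Some entered child has a link to $y$ with time in $U$, other than the
link by which it was first entered. This has probability at most
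$\beta\bt w\,\EE N\le64\bt^2/d$.
\end{enumerate}
These probabilities sum to at most $\frac18+72\bt^2/d\le\frac12$.

Suppose that none of the events occurs, but the walk returns to the parent. By
(1) and (2) it uses the entry link, so it reaches $(y,t)$ from below. By (4),
it can arrive in $\{y\}\times U$ from a child only along a link by which it
earlier left $\{y\}\times U$. If it left while moving upwards, it resumes
moving upwards from the same point. By induction along the walk, it therefore
enters $U$ at the lower end and covers $U$ upwards without gaps. So it spends
time at least $w$ at $y$, which is excluded by (1) and (3). This proves the
claim, and the case $y=\rho$ is the proposition.
\qed

\section{Proof of the results for the cubic lattice}

Write $z=2\nu$. Let $D$ be the step distribution of simple random walk on
$\Lambda$, and $D^j$ its $j$th convolution power. Thus
$\hat D(k)=\nu^{-1}\sum_i\cos k_i$. Fix an integer $n\ge9$ and define
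\[
\eta=\sum_vD^{2n}(v)G(v)=\frac1{|\Lambda|}\sum_k\hat D(k)^{2n}\hat G(k).
\]
Constants $C$ depend only on $n$ and $\theta$. We assume that $\nu$ is large,
and that $L$ is large depending on $\nu$ and $n$. Except in Section
\ref{sec-one}, we have $\theta=2$. The main step is an approximate renewal
equation for $G$, with coefficients
\begin{align*}
k_0&=-zb^2\Bigl[1+\tfrac16\theta^2\bigl(u^2+(1-u)^2\bigr)\Bigr],\\
k_1&=zb-zb^2\Bigl[1-\theta u(1-u)-\tfrac16\theta^2\bigl(u^2+2(1-u)^2\bigr)\Bigr].
\end{align*}

\begin{proposition}\label{prop-ren}
Let $\theta=2$ and $\beta z\le3$, and suppose that $\eta\le z^{-8}$. Then
\begin{equation}\label{ren}
G=c_0\delta_0+k_0G+k_1D*G+R,\qquad |R|\le\pi*G,
\end{equation}
where $0\le c_0\le2$. Here $\pi\ge0$ is supported within distance $3n$ of the
origin, and $\|\pi\|_1\le C_1z^{-2}$ for a constant $C_1=C_1(n)$.
\end{proposition}

We also use two known estimates. For fixed $j\ge1$,
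\begin{equation}\label{rw}
\max_vD^{2j}(v)\le C_jz^{-j},\qquad
\frac1{|\Lambda|}\sum_{k\ne0}\frac{|\hat D(k)|^j}{1-\hat D(k)}\le C_jz^{-j/2}.
\end{equation}
The first bound follows by counting closed walks. The second follows from it
by Cauchy--Schwarz. Indeed $|\Lambda|^{-1}\sum_{k\ne0}(1-\hat D)^{-2}$
converges for $\nu\ge5$ to a finite integral, which decreases in $\nu$ by
convexity.

The other estimate is the infrared bound, proved in \cite[(5.54)]{Uel} by the
method of \cite{DLS}; see also \cite{BKN}. We need only this consequence: for
integer $\theta\ge2$, $u\le\frac12$ and $\beta z\ge1$,
\begin{equation}\label{irb}
\hat\kappa(k)\le\frac{C}{1-\hat D(k)}\qquad(k\ne0).
\end{equation}
Note also that $0\le\hat G(k)\le\hat\kappa(k)$ for all $k$. To see this, let
$f_\gamma(t)$ be the sum of $e^{ik\cdot v}$ over the vertices $v$ with $(v,t)$
on the loop $\gamma$. Then
$|\Lambda|\hat G(k)=\EE\sum_\gamma|\int f_\gamma|^2$ and
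$|\Lambda|\hat\kappa(k)=\EE\sum_\gamma\int|f_\gamma|^2$.

\begin{proof}[Proof of Theorem \ref{thm-half}]
Take $n\ge A+9$. We have
\[
\lambda:=k_0+k_1=zb\bigl(1-(1+\alpha_*)b\bigr).
\]
At $\beta=\beta_*$ this equals $1+O(z^{-2})$, and
$\mathrm d\lambda/\mathrm db\ge z/2$ when $\beta z\le3$. So we can choose $C$
such that $\lambda\le1-2C_1z^{-2}$ for $\beta\le\beta_*-C\nu^{-3}$, and
$\lambda\ge1+2C_1z^{-2}$ for $\beta_*+C\nu^{-3}\le\beta\le3/z$.

Consider the first range, and suppose that $\eta\le z^{-8}$. Since $k_0\le0$,
\eqref{ren} gives $G\le2\delta_0+P*G$ with $P=(k_1D+\pi)/(1-k_0)\ge0$. We have
$1-\|P\|_1\ge\frac12C_1z^{-2}$, and therefore
\begin{equation}\label{green}
G\le2\sum_{j\ge0}P^{*j}.
\end{equation}
With $k_1'=k_1/(1-k_0)$,
\[
\operatorname{Re}\bigl(1-\hat P\bigr)\ge1-\|P\|_1+k_1'(1-\hat D)
\ge\tfrac14(1-\hat D),
\]
because $1-\|P\|_1+k_1'\ge\frac12$ and $1-\hat D\le2$. Sum \eqref{green}
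against $D^{2n}$ and use \eqref{rw}. This gives
\[
\eta\le\frac{Cz^2}{|\Lambda|}+Cz^{-n}\le\tfrac12z^{-8}.
\]
So $\eta$ takes no value in $(\frac12z^{-8},z^{-8}]$ in this range. But $\eta$
is continuous in $\beta$, and it is at most $Cz^{-n}$ at $\beta=0$. Hence
$\eta\le z^{-8}$ throughout the range, and \eqref{green} holds there. This
gives $\chi_L\le Cz^2$. It also gives exponential decay of $G$, since $P$ has
range at most $3n$. The bound \eqref{visit} below yields
$\kappa\le C(G+D*G)$, which completes (a).

In the second range we must have $\eta>z^{-8}$. Otherwise, summing \eqref{ren}
over $\Lambda$ would give $\chi_L\ge(\lambda-C_1z^{-2})\chi_L>\chi_L$. Since
$\eta\le Cz^{-n}\chi_L$, part (c) follows. If $u\le\frac12$, then \eqref{rw}
and \eqref{irb} give $\eta\le m_L+Cz^{-n}$, so $m_L\ge\frac12z^{-8}$. This
proves (b) for $\beta z\le3$. Larger $\beta$ is covered by Theorem
\ref{thm-one} with $t=3$.
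\end{proof}

The continuity argument above is the bootstrap familiar from the lace
expansion \cite{Sla}. The difficulty in Proposition \ref{prop-ren} is that the
error must be small \emph{relative to $G$}. We must show that the links near
the origin form a tree-like pattern even on the rare event that the origin is
joined to a distant point. We deduce this from the Lee--Yang theorem, which is
where $\theta=2$ is needed.

\subsection{Preliminary calculations}

Assume $\beta z\le3$. The Mecke formula \cite[Theorem 4.4]{LP} gives
\begin{equation}\label{mecke}
\EE\sum_{\zeta}F(\zeta,\om\setminus\zeta)
=\beta^k\int\EE\bigl[\theta^{\ell(\om\cup\zeta)-\ell(\om)}F(\zeta,\om)\bigr]\dd\zeta .
\end{equation}
The sum is over ordered $k$-tuples of distinct links of $\om$, and the
integral is over their edges, times and types. In upper bounds, each deleted
link thus costs a factor at most $\theta\beta\le6/z$. Deleting all links at
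the origin and summing over $k$ shows that
\[
G(0)\ge\PP(\text{no link at }0)\ge e^{-6}.
\]

Fix $x\in\Lambda$, and let $\gamma$ be the loop through $(x,0)$. From now on
$a_v$ is the length of $\gamma$ at $v$, and $g(v)=\EE a_v=G(x-v)$. We write
$\cO(\delta)$ for a quantity whose absolute value is at most
$\sum_v\pi(v)g(v)$, where $\pi\ge0$ does not depend on $x$, is supported
within distance $3n$ of the origin, and satisfies $\|\pi\|_1\le C\delta$.

Let $S$ be a set of at most three vertices within distance two of the origin.
If $x\notin S$, delete the link by which $\gamma$, followed from $(x,0)$,
first enters $S$. Its outer endpoint is then still on $\gamma$. If $x\in S$,
use $g(x)\ge e^{-6}$. In both cases,
\begin{equation}\label{visit}
\PP(\gamma\text{ visits }S)\le e^6\sum_{s\in S}g(s)
+\theta\beta\sum_{s\in S}\sum_{v\sim s}g(v)=\cO(1).
\end{equation}
Whether $\gamma$ visits $S$ does not depend on the links inside $S$. So, for
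$k\le4$,
\begin{equation}\label{visitk}
\PP(\gamma\text{ visits }S,\text{ and there are at least $k$ links inside }S)
=\cO(z^{-k}).
\end{equation}

\subsection{The Lee--Yang inequality}

For $\mu:\Lambda\to[0,\infty)$ and a loop $\gamma'$, let $\mu(\gamma')$ be the
sum over $v$ of $\mu(v)$ times the length of $\gamma'$ at $v$. Put
$Q_\mu=\sum_{\gamma'}\mu(\gamma')^2$. The next lemma is a mixed-moment form of
an inequality of Newman \cite{New}.

\begin{lemma}\label{lem-ly}
For $\theta=2$ we have
$\EE[\mu(\gamma)Q_\mu]\le3\,\EE[\mu(\gamma)]\,\EE[Q_\mu]$.
\end{lemma}

We use the Lee--Yang theorem of Asano \cite{As} and of Suzuki and Fisher
\cite{SF}. It says that, for finitely many spins $\frac12$,
\[
\tr\exp\Bigl(\sum_{\{v,w\}}\sum_{i=1}^3J^{(i)}_{vw}S^{(i)}_vS^{(i)}_w
+\sum_vh_vS^{(1)}_v\Bigr)\ne0
\]
if the couplings are real, $J^{(1)}_{vw}\ge\max(|J^{(2)}_{vw}|,|J^{(3)}_{vw}|)$,
and $\operatorname{Re}h_v>0$ for all $v$.

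\begin{proof}
By continuity we may assume $\mu>0$. Give the loops independent uniform signs,
and let $Y_v$ be the integral of the sign over the circle at $v$. By the loop
representation with external fields \cite[Section 3]{Uel},
\[
\EE\,e^{\sum_vh_vY_v}=\tr e^{-\beta H+2\sum_vh_vS_v^{(1)}}\big/\tr e^{-\beta H}.
\]
Let $X=\sum_v\mu(v)Y_v$ and $Y=Y_x$. Attach an extra spin to $x$ by an Ising
coupling of strength $J>0$, and put a field $h'$ on it. The Lee--Yang theorem
gives
\[
\EE[\cosh(JY)e^{hX}]+\tanh(h')\,\EE[\sinh(JY)e^{hX}]\ne0
\qquad(\operatorname{Re}h>0,\ \operatorname{Re}h'>0).
\]
Letting $h'\to0$, Hurwitz's theorem shows that the first expectation does not
vanish. So $f(h)=\EE[\sinh(JY)e^{hX}]/\EE[\cosh(JY)e^{hX}]$ is holomorphic on
the right half-plane. The values of $\tanh h'$ fill the right half-plane
except for the point $1$. Hence $f$ omits the open left half-plane, except
possibly $-1$. As $f(0)=0$, the open mapping theorem gives
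$\operatorname{Re}f\ge0$.

The Schwarz--Pick lemma now gives $f'(h)\le f(h)/h$ for $h>0$, so $f(h)/h$ is
nonincreasing. Divide by $J$ and let $J\to0$. We find that
\[
\frac{\EE[Ye^{hX}]}{h\,\EE[e^{hX}]}
=\EE[YX]+\frac{h^2}6\bigl(\EE[YX^3]-3\EE[YX]\,\EE[X^2]\bigr)+O(h^4)
\]
is nonincreasing. Thus $\EE[YX^3]\le3\EE[YX]\,\EE[X^2]$.

By invariance under rotations of time, we may replace $Y$ here by the sign of
$\gamma$. Averaging over the signs then gives $\EE[YX]=\EE\mu(\gamma)$,
$\EE[X^2]=\EE Q_\mu$, and
\[
\EE[YX^3]=\EE\bigl[\mu(\gamma)\bigl(3Q_\mu-2\mu(\gamma)^2\bigr)\bigr]
\ge\EE[\mu(\gamma)Q_\mu].\qedhere
\]
\end{proof}

For a vertex $s$, let $\mu_s(v)=D^n(v-s)$ and $\Theta_s=Q_{\mu_s}^{1/2}$. Then
$\mu_s(\gamma')\le\Theta_s$ for every loop $\gamma'$, and
$\EE\Theta_s^2=\eta\le1$. Apply the lemma to $\mu=\mu_s+\sqrt\eta\,\delta_v$,
for which $\EE Q_\mu\le4\eta$. This gives
$\EE[a_v\Theta_s^2]\le12\sqrt\eta\,\bigl(g(v)+\EE\mu_s(\gamma)\bigr)$. By
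Cauchy--Schwarz,
\begin{equation}\label{key}
\EE[a_v\Theta_s]\le4\eta^{1/4}\Bigl(g(v)+\sum_w\mu_s(w)g(w)\Bigr).
\end{equation}

\subsection{Excursions}

Let $S=\{0\}$, or $S=\{0,y\}$ with $y\sim0$. An \emph{excursion} is a piece of
a loop that starts by leaving $S$ and ends when it next enters $S$. Let $B_S$
be the event that some excursion leaves and enters along different edges.

\begin{lemma}\label{lem-exc}
If $\eta\le z^{-8}$, then $\PP(B_S)\le Cz^{-2}$ and
$\PP(B_S,\ \gamma\text{ visits }S)=\cO(z^{-2})$.
\end{lemma}

\begin{proof}
On $B_S$, take such an excursion, and let $p$ and $q$ be its first and last
vertices outside $S$. There are no triangles, so $p\ne q$. We measure
distances in the graph of occupied edges with $S$ removed, and mark some links
as follows.

\emph{Short case: $p$ and $q$ are within distance $2n$.} There is a path of
$k$ distinct links from $S$ to $S$, with $3\le k\le2n+2$. Mark these links.
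The number of $k$-step walks from $S$ to $S$ is at most
$Cz^{\lfloor k/2\rfloor}\le Cz^{k-2}$. So such paths have total weight at most
$Cz^{-2}$ in \eqref{mecke}.

\emph{Long case: the distance exceeds $2n$.} Let $U_p$ and $U_q$ be the balls
of radius $n-2$ about $p$ and $q$. The excursion contains an arc that leaves
$U_p$ along a link, enters $U_q$ along a link, and avoids $U_p\cup U_q\cup S$
in between. Extend these two links back to $S$, using geodesics to $p$ and to
$q$, and then the first and last links of the excursion. This gives two
disjoint paths of $n$ links starting in $S$, which we mark. Each marked link
touches $U_p\cup U_q$, so the interior of the arc uses none of them. After the
marked links are deleted, the terminal points of the two paths therefore lie
on the same loop.

In the long case apply \eqref{mecke}, and integrate first over one of the two
paths, starting at $s\in S$ say. Its terminal point is distributed as $\mu_s$,
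with a uniform time. So this integral is at most
$(\theta\beta z)^n\Theta_s\le C\Theta_s$, wherever the other path ends. The
other path has total weight at most $C$. Together with the short case, this
gives
\[
\PP(B_S)\le Cz^{-2}+C\sum_{s\in S}\EE\Theta_s\le Cz^{-2}+C\sqrt\eta\le Cz^{-2}.
\]
For $x\in S$ this also proves the second claim, because $g(x)\ge e^{-6}$.

Suppose that $x\notin S$ and that $\gamma$ visits $S$. Follow $\gamma$ from
$(x,0)$ until it first meets a link $\zeta$ that is marked or leads into $S$.
Let $(v,t)$ be the endpoint at which it meets $\zeta$. Delete the marked links
and $\zeta$. Then $(v,t)$ is still on $\gamma$. In the long case the arc is
also intact, since it avoids $S$. We apply \eqref{mecke}, summing over the
boundedly many roles of $\zeta$. If $\zeta$ is unmarked, it is an additional
link at $S$, of total weight at most $C$.

In the short case, integration over $t$ gives $g(v)$, and the contribution is
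$\cO(z^{-2})$. In the long case, at least one of the two paths does not
contain $\zeta$. We integrate over that path first and obtain $C\Theta_s$,
which does not depend on $t$. Integration over $t$ then gives
$\EE[a_v\Theta_s]$, and the remaining links have total weight at most $C$. By
\eqref{key}, the contribution is $\cO(\eta^{1/4})=\cO(z^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-ren}}

Suppose that $B_S$ fails and that no edge leaving $S$ is multiple. Then each
excursion returns through the link by which it left, and the loop resumes its
motion where it was interrupted. So the loops that visit $S$ are those of the
graph induced on $S$, with the excursions inserted at single points. This
remains true if links are added inside $S$.

For $S=\{0,y\}$, let $H_y$ be the event that these two conditions hold and the
edge $0y$ is empty. By \eqref{visitk} and Lemma \ref{lem-exc},
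\begin{equation}\label{Hy}
\PP(H_y^c,\ \gamma\text{ visits }\{0,y\})=\cO(z^{-1}).
\end{equation}
On $H_y$, each of the two circles lies in a single loop, and these two loops
differ. Hence $(a_0,a_y)$ equals $(0,0)$, $(1,0)$ or $(0,1)$.

Let $x\ne0$, and let $I$ be the indicator that $\gamma$ visits $0$. Let $N$ be
the number of links $\zeta$ at $0$ such that, in $\om\setminus\zeta$, the loop
$\gamma$ avoids $0$ and contains the other endpoint of $\zeta$. Such a link is
the first link at $0$ met by $\gamma$, so $N\le I$. We compute $g(0)$ as
$\EE N+\EE[a_0-N]$.

\emph{The term $\EE N$.} A link counted by $N$ merges two loops. So
\eqref{mecke} gives the exact identity
\[
\EE N=b\sum_{y\sim0}\bigl(g(y)-\EE[a_yI]\bigr).
\]
We split $\EE[a_yI]$ according to the number of links on $0y$. With no link,
$a_yI>0$ forces $B_{\{0,y\}}$, so the contribution is $\cO(z^{-2})$. Two or
more links contribute $\cO(z^{-2})$ by \eqref{visitk}. For exactly one link we
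use \eqref{mecke}. On $H_y$, adding the link gives the weight $1/\theta$ and
turns $a_yI$ into $a_0+a_y$. By \eqref{Hy}, the contribution is
$b(g(0)+g(y))+\cO(z^{-2})$. Thus
\begin{equation}\label{EN}
\EE N=\sum_{y\sim0}\bigl[(b-b^2)g(y)-b^2g(0)\bigr]+\cO(z^{-2}).
\end{equation}

\emph{The term $\EE[a_0-N]$.} We have $|a_0-N|\le I$. If $B_{\{0\}}$ fails and
no edge at $0$ is multiple, then $a_0=N=I$. By \eqref{visitk}, edges at $0$
with at least three links contribute $z\,\cO(z^{-3})$, and pairs of multiple
edges contribute $z^2\cO(z^{-4})$. With Lemma \ref{lem-exc} this gives
\[
\EE[a_0-N]=\sum_{y\sim0}
\EE\bigl[a_0-N;\ 0y\text{ has exactly two links}\bigr]+\cO(z^{-2}).
\]
Apply \eqref{mecke} to the two links, which gives a factor $\beta^2/2$. By
\eqref{Hy}, we may restrict the remaining configuration to $H_y$, at a total
cost of $z\beta^2\cO(z^{-1})=\cO(z^{-2})$. On $H_y$, two added links have
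weight $1$ if they are of the same type, and weight $1/\theta$ otherwise. We
use the lengths recalled in Section \ref{sec-prelim}.
\begin{itemize}
\item Suppose $a_0=1$ before the links are added. Then afterwards $N=1$. The
mean of $a_0$ is $\frac23$ for equal types and $1$ for different types.
\item Suppose $a_y=1$ before the links are added. Then afterwards $N=0$. The
mean of $a_0$ is $\frac13$ for two crosses, $\frac23$ for two double-bars, and
$1$ for different types.
\end{itemize}
Using \eqref{Hy} once more, we obtain
\begin{multline*}
\EE[a_0-N]=\frac{\beta^2}2\sum_{y\sim0}\Bigl[-\frac{u^2+(1-u)^2}3\,g(0)\\
+\Bigl(\frac{2u(1-u)}\theta+\frac{u^2+2(1-u)^2}3\Bigr)g(y)\Bigr]+\cO(z^{-2}).
\end{multline*}
Adding this to \eqref{EN}, and recalling that $g(v)=G(x-v)$, gives \eqref{ren}
at every $x\ne0$.

At $x=0$ we set $R(0)=0$, so that $c_0=(1-k_0)G(0)-k_1G(y)$ for any $y\sim0$.
Here $G(0)\ge e^{-6}$, while
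\[
G(y)\le\PP(0y\text{ is occupied})+\PP(B_{\{0,y\}})\le C/z.
\]
Hence $0\le c_0\le2$ for large $z$.
\qed

\subsection{Proof of Theorem \ref{thm-one}}\label{sec-one}

Now $\theta\ge2$ is an integer and $\beta z\ge t$. Let
$\psi(\beta)=|\Lambda|^{-1}\log\tr e^{-\beta H}$, with $H$ as in \eqref{ham}.
Use the product of diagonal density matrices with entries
$x_1,\dots,x_\theta$ as a trial state. In this state $\mathsf T_e$ and
$\mathsf Q_e$ both have mean $\sum_ix_i^2$. The Gibbs variational principle
and the convexity of $\psi$ give
\[
\frac{\beta z}2\langle A_e\rangle=\beta\psi'(\beta)\ge\psi(\beta)-\psi(0)
\ge\frac{\beta z}2\sum_ix_i^2-\sum_ix_i\log(\theta x_i).
\]
The expected number of links on $e=0y$ is $\beta\langle A_e\rangle$. So
\eqref{mecke} gives $\langle A_e\rangle\le\theta^{-1}+\theta\kappa(y)$, and
therefore
\begin{equation}\label{nn}
\theta\kappa(y)\ge\Bigl(\sum_ix_i^2-\frac1\theta\Bigr)
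-\frac2t\sum_ix_i\log(\theta x_i).
\end{equation}
For $\theta\ge3$, take $x_1=1-1/\theta$ and the other entries equal. The right
side of \eqref{nn} becomes
\[
\frac{(\theta-2)^2}{\theta(\theta-1)}
-\frac2t\,\frac{\theta-2}\theta\log(\theta-1),
\]
which is positive because $t>t_\theta$. For $\theta=2$, take
$x_{1,2}=\frac12(1\pm\delta)$. The right side is then
$(\frac12-\frac1t)\delta^2+O(\delta^4)$, which is positive for small $\delta$.

Thus $\kappa(y)\ge2c$ for some $c=c(\theta,t)>0$. On the other hand,
\eqref{rw} and \eqref{irb} give
\[
\kappa(y)=\frac1{|\Lambda|}\sum_k\hat D(k)\hat\kappa(k)\le m_L+Cz^{-1/2}.
\]
Hence $m_L\ge c$ when $\nu$ is large.
\qed

\end{document}
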